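\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage[totalheight=22cm,totalwidth=14cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{sit}[thm]{Situation}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\PP{{\mathbb P}} \def\A{{\mathbb A}}
\def\cA{{\mathcal A}} \def\cE{{\mathcal E}} \def\cF{{\mathcal F}}
\def\cG{{\mathcal G}} \def\cH{{\mathcal H}} \def\cK{{\mathcal K}}
\def\cO{{\mathcal O}} \def\cU{{\mathcal U}} \def\cV{{\mathcal V}}
\def\cX{{\mathcal X}} \def\sH{{\mathscr H}}
\def\na{\nabla} \def\an{{\rm an}} \def\wt{\widetilde}
\def\tr{\mathop{\rm tr}} \def\End{\mathop{\rm End}}
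\def\Spec{\mathop{\rm Spec}}

\title{Existence of $p$-adic differential equations with maximal radius
of convergence on Berkovich curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

On a Riemann surface, a linear differential equation has a full set of
solutions on every disk that avoids its singularities. Over a $p$-adic
field this property is exceptional. Baldassarri and Di Vizio \cite{BDV}
measured its failure by a function on the Berkovich space, the radius of
convergence, and proved the first continuity theorems for that function.
For a given equation on a curve, the radius is now well understood
\cite{Bal,Pul,PP,KeLG}. This paper is about the complementary question:
\emph{where are the equations for which there is no failure?} These are the
equations on which Dwork's theory and rigid cohomology are built. They are
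usually obtained from a Frobenius structure or from a Schottky
uniformization. We prove that they exist on every hyperbolic curve, by a
method that uses neither.

We work throughout in the following

\begin{sit}\label{sit}
The field $k$ is a complete algebraically closed extension of $\Q_p$, where
$p$ is any prime. The curve $X$ is smooth, projective and connected over
$k$, of genus $g$, and $D\subset X(k)$ is a set of $r$ points with
$2g-2+r>0$. Nothing is assumed about the reduction of $(X,D)$. Connections
have rank $n$ and at most logarithmic poles along $D$. We set
$$N=n^2(g-1)+1+r\binom n2 .$$
\end{sit}

\begin{defn}
A connection is \emph{of Robba type} if, for every complete algebraically
closed extension $K/k$, it is trivial on every open disk in
$(X\setminus D)_K^\an$.
\end{defn}

This is the Robba condition of \cite[\S5]{KeCP}, imposed at all points. It
forces the exponents along $D$ to lie in $\Z_p$ \cite[\S6]{KeCP}. If $X$ has
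good reduction and $D=\emptyset$, it says that the connection is a convergent
isocrystal on the special fiber. In general it is equivalent to $R=1$, where
$R\in(0,1]$ is the least of the generic radii of convergence at the vertices
of a fixed semistable model (\S\ref{sec:gen}). For a family of connections
parametrized by a variety $S$, we obtain a function $s\mapsto R(s)$ on
$S^\an$ and the \emph{Robba locus}
$$\Lambda=\{s\in S^\an : R(s)=1\}.$$
A point $s\in\Lambda$ is a connection of Robba type over the valued field
$\sH(s)$.

Our first family is that of the Fuchsian equations with given exponents. Put
$\cK=\Omega^1_X(D)$ and let $\cA$ be a line bundle. A \emph{Fuchsian
operator}, or oper, is a logarithmic differential operator
$\cA\to\cA\otimes\cK^n$ of order $n$ with symbol $1$. Its exponents
$\alpha_{z,1},\dots,\alpha_{z,n}$ at the points $z\in D$ satisfy the Fuchs
relation
\begin{equation}\label{eq:fuchs}
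\sum_{z,j}\alpha_{z,j}=n\deg\cA+\binom n2(2g-2+r).
\end{equation}
The operators with given exponents form an affine space of dimension $N$. Its
coordinates are the \emph{accessory parameters}. A parameter has weight $i$ if
it first occurs in the coefficient of the $(n-i)$-th derivative. Dwork's
accessory parameter problem asks for which values of the parameters the
radius of convergence is maximal.

\begin{thm}\label{thm:A}
Let $\alpha_{z,j}\in\Z_p$ satisfy \eqref{eq:fuchs}. Let $S$ be the space of
Fuchsian operators with these exponents, or the subspace on which the
determinant is a given connection of Robba type with the corresponding
residues. Then $\Lambda$ is nonempty and compact, and it is contained in no
countable union of proper Zariski closed subsets of $S$. If $\dim S>0$, then
for all $s\in S^\an$
\begin{equation}\label{eq:green}
-\log R(s)=\sup_P\ \frac1{\deg P}\log\frac{|P(s)|}{\|P\|_\Lambda},
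\end{equation}
where $P$ runs over the nonconstant polynomials on $S$, $\deg$ is the
weighted degree, and $\|\ \|_\Lambda$ is the supremum norm on $\Lambda$.
\end{thm}

Formula \eqref{eq:green} says that $-\log R$ is the Green function of
$\Lambda$. The equations of Robba type therefore determine the radius $R$ of
all the others. The case $n=2$ is a $p$-adic counterpart of the existence of
the uniformizing equation of Klein and Poincar\'e.

\begin{cor}\label{cor:unif}
After a ground extension, every smooth projective curve of genus $g\ge2$ over
$k$ carries a projective connection whose developing map is defined on every
open disk of the curve.
\end{cor}

Our second family consists of the connections on a fixed vector bundle. The
result is an analogue of the existence theorem of Narasimhan and Seshadri
\cite{NS}, with convergence in place of unitarity.

\begin{thm}\label{thm:B}
Let $D=\emptyset$. After a ground extension, every semistable vector bundle of
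degree $0$ on $X$ carries a connection of Robba type. If the bundle is stable,
the Robba locus in the space of its connections is compact and Zariski dense.
\end{thm}

In particular, on a curve with good reduction every semistable bundle of degree
$0$ underlies a convergent isocrystal after a ground extension, whatever the
reduction of the bundle may be.

Both theorems come from one principle. Call a family over $S$ \emph{closed} if
a point of $S(k((h)))$ lies in $S(k[[h]])$ whenever its connection preserves a
lattice at the generic point of the closed fiber of $X\times\Spec k[[h]]$. This
condition is algebraic: it involves neither $p$ nor the absolute value.

\begin{thm}\label{thm:C}
Consider a closed family of connections with fixed exponents in $\Z_p$ over an
irreducible affine variety $S$ of dimension $\ge N$. Then $\Lambda$ is nonempty
and compact, and it is contained in no countable union of proper Zariski closed
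subsets of $S$.
\end{thm}

Let us recall what was known. On Mumford curves, Corollary \ref{cor:unif}
follows from Schottky uniformization \cite{Mum}. On the same curves Faltings
\cite{Fal} and van der Put and Reversat \cite{PR} showed that semistable
bundles of degree $0$ come from representations of the Schottky group, which
gives the existence statement of Theorem \ref{thm:B}. For odd $p$, Mochizuki
\cite{Moc} constructed projective connections with Frobenius structure on his
canonical liftings of ordinary curves. Beukers \cite{Beu} studied the accessory
parameter problem for certain equations of order two with four singular points;
see also \cite[\S5]{KeCP}. The first approximation to the problem is the
nilpotence of the $p$-curvature, treated by Dwork \cite{Dw}, Mochizuki
\cite{Moc} and Joshi and Pauly \cite{JP}. Wakabayashi \cite{Wak} treats dormant
opers of higher level. For good reduction over a local field, Abe and Yu
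\cite{AY} show that $R$ is continuous on the moduli space of connections, and
that the set $R>p^{-1/(p-1)}$ is the tube of the nilpotent cone. To our
knowledge, there was no existence theorem valid for every curve, or for every
stable bundle, even with good reduction and $n=2$.

The main step of the proof is an exact formula (Theorem \ref{thm:formula}).
Locally on $S^\an\setminus\Lambda$, the function $1/R$ is, up to a constant, the
maximum of powers of the absolute values of \emph{exactly $N$} regular
functions. To prove it, we use the Dwork--Robba estimate to show that
$\na^{p^m}$ is almost linear for large $m$, uniformly in $s$. Its characteristic
polynomial then reduces to a point of the Hitchin base of the special fiber, and
that base has dimension $N$. On an affine variety of dimension $\ge N$, a maximum
of $N$ such functions cannot attain its minimum on a compact set only. So the
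minimum of $1/R$ must be attained on $\Lambda$.

The ground extension can be taken to depend on $k$ alone, and over $k$ itself
there are connections with $R$ arbitrarily close to $1$ (Remark
\ref{rmk:field}). We do not prove that $\Lambda$ always has a $k$-rational
point. We make no claim about Frobenius structures, nor about a canonical choice
of a point in $\Lambda$.

\section{Generalities and notation}\label{sec:gen}

We normalize $|p|=1/p$ and set $\omega=p^{-1/(p-1)}$. Then
$\omega^m\le|m!|\le pm\,\omega^m$ for $m\ge1$, and $|q!|=\omega^{q-1}$ if $q$ is
a power of $p$. For a valued field $F$, we write $F^\circ$ for its valuation
ring and $\wt F$ for its residue field. An extension $K/k$ is \emph{large} if it
is complete and algebraically closed and $|K^\times|=\R_{>0}$. Every point of a
$k$-analytic space comes from a $K$-rational point for some large $K$.

\subsection{Semistable model and charts}

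We refer to \cite{BPR} for semistable reduction. Let $\cX$ be the formal stable
model of $(X,D)$, with a projective line inserted at each node where a component
meets itself. Let $(\wt X,\wt D)$ be its special fiber. We still write $\cK$ for
the relative dualizing sheaf twisted by the marked sections. The generic points
of $\wt X$ correspond to finitely many points of $X^\an$, the \emph{vertices}.
They lie on the minimal skeleton of $X\setminus D$, so no open disk of
$(X\setminus D)^\an$ contains a vertex \cite[\S2]{KeCP}. All this is compatible
with ground extension.

We fix a finite covering of $\cX$ by \emph{charts} $(\cU,x)$. Here $\cU$ is an
affine formal open with generic fiber $U$, and $x\in\cO(\cU)$ is invertible on
$U\setminus D$, vanishes on $U\cap D$, and is such that $dx/x$ generates $\cK$
on $\cU$. Near a smooth unmarked point, take for $x$ an invertible \'etale
coordinate. Near a marked point, take an equation of the section. Near a node,
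take the first coordinate of an \'etale map to $xy=a$. Since $\wt X$ is reduced,
$\cO(\cU)$ consists of the $f\in\cO(U)$ with $|f(\eta)|\le1$ at all vertices
$\eta\in U$. With $\theta=x\,d/dx$, the operator
\begin{equation}\label{eq:theta}
x^m\na_{d/dx}^m=\na_\theta(\na_\theta-1)\cdots(\na_\theta-m+1)
\end{equation}
acts on the sections over $U$ of any logarithmic connection. It does not change
when $x$ is multiplied by a constant.

\begin{lemma}\label{lem:dim}
Let $N_i=\dim H^0(\wt X,\cK^i(-\wt D))$. Then $N_1=g$ and $N_1+\dots+N_n=N$.
For $i\ge2$ the group $H^1(\wt X,\cK^i(-\wt D))$ vanishes. The same holds on
$X$.
\end{lemma}

\begin{proof}
The sheaf $\cK(-\wt D)$ is dualizing, so $N_1=g$. The degree of $\cK$ is
nonnegative on each component and positive on at least one. As $\wt X$ is
reduced and connected, $H^0(\cK^{1-i})=0$ for $i\ge2$. Duality gives the
vanishing of $H^1$, and Riemann--Roch gives $N_i=(2i-1)(g-1)+(i-1)r$.
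\end{proof}

\subsection{The generic radius}

Let $\eta$ be a vertex of $X_K$ and $F=\sH(\eta)$. A \emph{coordinate} at $\eta$
is a function $x$ that is \'etale on a formal neighborhood of the corresponding
generic point. A chart function, rescaled so that $|x(\eta)|=1$, is a
coordinate. Put $\partial=d/dx$ and $\partial^{[m]}=\partial^m/m!$. The
operators $\partial^{[m]}$ preserve $F^\circ$. Testing on $1,x,x^2,\dots$ shows
that a finite sum $\sum f_m\partial^{[m]}$ has operator norm $\max|f_m|$ on $F$.

Let $M$ be a differential module of rank $n$ over $F$. We write $\na$ for
$\na_\partial$, and $\na^{[m]}=\na^m/m!$. Let $\rho(M)$ be the spectral radius
of $\na$. In a basis $(e_i)$, write $\na^me_i=\sum_j(G_m)_{ij}e_j$. Then
$$\rho(M)=\max\bigl(\omega,\ \limsup_m|G_m|^{1/m}\bigr),$$
and $R(M)=\omega/\rho(M)$ is the radius of convergence of $M$ in the generic
unit disk \cite[6.2.5, \S9.7]{Ke}. It does not depend on $x$ and is invariant
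under ground extension. We use two classical results.

The theorem of Dwork and Robba (\cite[IV.3.1]{DGS}, \cite[4.1]{BDV}) gives,
for $m\ge1$,
\begin{equation}\label{eq:DR}
|G_m/m!|\le m^{n-1}R(M)^{-m}\max_{j<n}|G_j|.
\end{equation}
The theorem of Christol and Dwork \cite[6.5.3]{Ke} says that if $M$ is the
cyclic module defined by $\partial^n+c_1\partial^{n-1}+\dots+c_n$, or its dual,
then
\begin{equation}\label{eq:CD}
\max(1,\rho(M))=\max\bigl(1,\ \max_i|c_i|^{1/i}\bigr).
\end{equation}

For a connection $(\cE,\na)$ on $X_K$, let $\rho$ be the maximum of the numbers
$\rho(\cE\otimes\sH(\eta))$ over all vertices $\eta$, and let $R=\omega/\rho$.

\subsection{Transfer}

The following is a form of Dwork's transfer theorem.

\begin{lemma}
A connection $(\cE,\na)$ is of Robba type if and only if $R=1$.
\end{lemma}

\begin{proof}
A connection of Robba type is trivial on the generic unit disk at each vertex,
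so $R=1$. Conversely, assume $R=1$. Let $\Delta\subset(X\setminus D)_K^\an$ be
an open disk and $z\in\Delta(K)$. Since $\Delta$ is connected and contains no
vertex, it lies in one formal fiber, hence in the generic fiber $U$ of a chart.
The function $x$ is invertible on $\Delta$, so $|x(z)/x-1|<1$ there. Let
$v\in\cE(U)$. By \eqref{eq:theta}, $x^m\na^{[m]}v\in\cE(U)$. The norms of these
sections grow subexponentially at the vertices, and hence on $U$. Therefore
$$\sum_{m\ge0}\Bigl(\frac{x(z)}x-1\Bigr)^m x^m\na^{[m]}v$$
converges on $\Delta$. Its sum is horizontal and takes the value $v(z)$ at $z$.
\end{proof}

\section{The Dwork--Robba theorem and the spectral differentials}
\label{sec:local}

In this section $K$ is large, $F=\sH(\eta)$ for a vertex $\eta$ of $X_K$, and
$M$ is a differential module of rank $n$ over $F$. We fix $\rho_0>\omega$ and
set
$$\kappa=\sup_{j\ge1}|(j-1)!|\,\rho_0^{-j}<\infty .$$
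A \emph{lattice} is a finitely generated $F^\circ$-submodule $L$ that spans $M$.
It is free, and it is the unit ball of a norm $|\ |_L$. The corresponding norm
on $K$-linear operators is $\|\ \|_L$.

\subsection{Adapted lattices}

For $\tau\ge\rho_0$, put $w_m(\tau)=\max_{0\le i\le m}\tau^i/|i!|$.

\begin{defn}
A lattice $L$ is \emph{$\tau$-adapted} if $\|\na^{[m]}\|_L\le w_m(\tau)$ for all
$m$.
\end{defn}

\begin{lemma}\label{lem:adapt}
\begin{enumerate}
\item Let $t\in K$ with $|t|=\tau$. A lattice spanned by a set that is stable
under $t^{-1}\na$ is $\tau$-adapted.
\item If $L$ is $\tau$-adapted, then for $f\in F$ and $Q\ge1$
\begin{equation}\label{eq:comm}
\|[\na^Q,f]\|_L\le|Q!|\,w_{Q-1}(\tau)\,|f|\le\kappa|Q|\,\tau^Q|f|,
\end{equation}
and $\|\na^Q\|_L\le\max(1,\kappa|Q|)\,\tau^Q$. The $F$-linear map that agrees
with $\na^Q$ on a basis of $L$ differs from $\na^Q$ by an operator of norm at
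most $\kappa|Q|\tau^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Leibniz rule $\na^{[m]}(fv)=\sum_{i\le m}\partial^{[m-i]}(f)\na^{[i]}v$
gives 1 and the first inequality in \eqref{eq:comm}. For $i=Q-j$ with $j\ge1$
we have $|Q!/i!|\le|Q|\,|(j-1)!|$, which gives the second inequality and the
bound on $\na^Q$. If $(e_i)$ is the chosen basis, the difference in the last
assertion sends $\sum f_ie_i$ to $\sum[\na^Q,f_i]e_i$.
\end{proof}

The point of the next proposition is that the constant is uniform, although
$\sigma$ is allowed to equal the spectral radius.

\begin{prop}\label{prop:lattice}
Given $B\ge1$, there is a constant $C$ depending only on $p,n,\rho_0,B$ with the
following property. If $L_0$ is a lattice with $\|\na\|_{L_0}\le B$ and
$\sigma\ge\max(\rho_0,\rho(M))$, then there is a $\sigma$-adapted lattice $L$
with
$$|\ |_L\le|\ |_{L_0}\le C\,|\ |_L .$$
\end{prop}

\begin{proof}
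Fix a power $Q_1$ of $p$ with $2^n\kappa|Q_1|<1$, and put
$\tau=2^{1/Q_1}\sigma$. Choose $t,t_1\in K$ with $|t|=\sigma$ and $|t_1|=\tau$.
For a basis $(e_i)$ of $L_0$ and $m\ge1$, the estimate \eqref{eq:DR} gives
$$|t_1^{-m}\na^me_i|_{L_0}\le pB^{n-1}m^n\,2^{-m/Q_1}.$$
The right side tends to $0$ and is bounded by a constant $C_1\ge1$ depending only
on $p,n,\rho_0,B$. So the vectors $t_1^{-m}\na^me_i$, for $m\ge0$, span a lattice
$L_1\supset L_0$ with $|\ |_{L_0}\le C_1|\ |_{L_1}$. It is $\tau$-adapted by
Lemma \ref{lem:adapt}.

Let $\Psi=t^{-Q_1}\na^{Q_1}$, and let $T$ be the $F$-linear map that agrees with
$\Psi$ on a basis of $L_1$. By the same lemma, $\|T\|_{L_1}\le2$ and
$\|\Psi-T\|_{L_1}\le2\kappa|Q_1|$. Let $\lambda$ be the maximum of $1$ and the
absolute values of the eigenvalues of $T$. Choose $\ell\in K$ with
$|\ell|=\lambda$, and set
$$L_2=\sum_{a=0}^{n-1}(T/\ell)^aL_1 .$$
Then $|\ |_{L_2}\le|\ |_{L_1}\le2^{n-1}|\ |_{L_2}$, so $\|\Psi-T\|_{L_2}<1$. By
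the Cayley--Hamilton theorem, $\|T\|_{L_2}\le\lambda$. It follows that
$\|\Psi^a-T^a\|_{L_2}<\lambda^a$ for all $a\ge1$. If $\lambda>1$, then
$\|T^a\|_{L_2}=\lambda^a$, and $\Psi$ has spectral radius $\lambda$. This is
impossible, because that spectral radius is $(\rho(M)/\sigma)^{Q_1}\le1$. Hence
$\lambda=1$ and $\Psi L_2\subset L_2$.

The set of the vectors $t^{-m}\na^mv$, with $v\in L_2$ and $0\le m<Q_1$, is
therefore stable under $t^{-1}\na$. Let $L$ be its $F^\circ$-span. For $m<Q_1$,
the vector $\na^m(fv)$ depends $F^\circ$-linearly on the jet
$(\partial^{[j]}f)_{j<Q_1}$. The jets of $1,x,\dots,x^{Q_1-1}$ form a basis of
$(F^\circ)^{Q_1}$. So $L$ is finitely generated, and it is $\sigma$-adapted by
Lemma \ref{lem:adapt}. We may take $C=2^{n-1}C_1(B/\omega)^{Q_1}$.
\end{proof}

\subsection{Spectral differentials}

Fix $t\in K$ with $\sigma=|t|\ge\max(\rho_0,\rho(M))$. Let $q$ be the least of the
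numbers $1,p,p^2,\dots$ such that $\sigma^q>|q!|$. Since $|Q!|=\omega^{Q-1}$, a
power $Q$ of $p$ satisfies $\sigma^Q>|Q!|$ exactly when $Q\ge q$.

\begin{prop}\label{prop:beta}
There are elements $\beta_i\in(\Omega^1_{\wt F/\wt K})^{\otimes i}$, for
$1\le i\le n$, which depend on $M$ and $t$ but not on the coordinate, and have the
following properties.
\begin{enumerate}
\item Let $L$ be $\sigma$-adapted, let $Q\ge q$ be a power of $p$, and let $T$ be an
$F$-linear map with $\|T-t^{-Q}\na^Q\|_L<1$. Then $\det(Z-T)$ lies in $F^\circ[Z]$
and reduces to
$$Z^n+\sum_{i=1}^n\bigl(\beta_i/(dx)^i\bigr)^QZ^{n-i}.$$
\item All the $\beta_i$ vanish if and only if $\rho(M)<\sigma$.
\item If $\rho(\det M)<\sigma$, then $\beta_1=0$.
\end{enumerate}
\end{prop}

These invariants are close relatives of the refined radii of Xiao \cite{Xiao}. The
extraction of the $q$-th root below extends to higher level the descent of the
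characteristic polynomial of the $p$-curvature \cite{LP}.

\begin{proof}
If $i=\sum a_jp^j$ is the expansion of $i$ in base $p$, then
$\sigma^i/|i!|=\prod_j(\sigma^{p^j}/|p^j!|)^{a_j}$. By the choice of $q$,
\begin{equation}\label{eq:w}
w_m(\sigma)=1\quad(m<q),\qquad w_q(\sigma)=\sigma^q/|q!|>1 .
\end{equation}
Take a $\sigma$-adapted lattice $L$, which exists by Proposition
\ref{prop:lattice}, and put $\wt L=L\otimes\wt F$. The operators $\na^{[m]}$, for
$m<q$, preserve $L$, and so does $\psi=t^{-q}\na^q$. By \eqref{eq:comm} and
\eqref{eq:w}, the induced map $\wt\psi$ on $\wt L$ is $\wt F$-linear.

The map $v\mapsto\sum_{m<q}\na^{[m]}(v)\,y^m$ from $\wt L$ to $\wt L[y]/(y^q)$ is
semilinear for the ring homomorphism
$\vartheta:f\mapsto\sum_{m<q}\partial^{[m]}(f)\,y^m$. It sends a basis to a basis,
and it commutes with $\wt\psi$. So, if $A$ is a matrix of $\wt\psi$, the matrices
$\vartheta(A)$ and $A$ are conjugate over $\wt F[y]/(y^q)$. The coefficients of
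$\det(Z-\wt\psi)$ are therefore killed by $\partial^{[m]}$ for $0<m<q$. These
operators are $\wt F^q$-linear, and $1,x,\dots,x^{q-1}$ is a basis of $\wt F$ over
$\wt F^q$, so their common kernel is $\wt F^q$. We can thus write
$$\det(Z-\wt\psi)=Z^n+\sum_ic_i^q\,Z^{n-i},\qquad c_i\in\wt F,$$
and we set $\beta_i=c_i\,(dx)^i$.

A map $T$ as in 1 preserves $L$ and reduces to $\wt\psi^{Q/q}$. This proves 1 for the
lattice $L$. If $L'$ is another adapted lattice and $Q$ is large, Lemma
\ref{lem:adapt} provides a single $T$ that satisfies the hypothesis of 1 for both $L$
and $L'$. So $\beta_i$ does not depend on $L$.

Let $x'$ be another coordinate, and $\partial'=u\,\partial$ with $|u|=1$. The operator
$\partial'^{[m]}$ has norm $1$, so
$$\partial'^{[m]}\in u^m\partial^{[m]}+\sum_{j<m}F^\circ\partial^{[j]} .$$
As $w_m$ is nondecreasing in $m$, the lattice $L$ is also adapted for $x'$. By
\eqref{eq:w}, $\wt\psi'=u^q\wt\psi$, so $c_i'=u^ic_i$. Since $dx=u\,dx'$, the element
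$\beta_i$ does not depend on the coordinate.

If $\wt\psi$ is not nilpotent, then $\|\psi^a\|_L=1$ for all $a$, and $\rho(M)=\sigma$.
Suppose that $\wt\psi$ is nilpotent. By \eqref{eq:comm} and \eqref{eq:w}, $\psi$ is the
sum of an $F$-linear lift of $\wt\psi$ and an operator of norm $<1$. So
$\|\psi^n\|_L<1$ and $\rho(M)<\sigma$. This proves 2.

Finally, $w_iw_j\le w_{i+j}$, so $\det L$ is $\sigma$-adapted by the Leibniz rule. In
the expansion of $\na^{[q]}(e_1\wedge\dots\wedge e_n)$, the terms in which all orders are
$<q$ have norm $\le1<w_q(\sigma)$. Hence the map $\wt\psi$ of $\det M$ is the trace of
that of $M$. So $\beta_1(\det M)=\beta_1(M)$, and 3 follows from 2.
\end{proof}

\section{The function $s\mapsto R(s)$ and its maximum principle}

In this section $S$ is an irreducible affine variety over $k$. A \emph{family} over $S$
is a vector bundle $\cE$ of rank $n$ on $X\times S$ with a connection $\na$ relative to
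$S$, logarithmic along $D$. We assume that the characteristic polynomials of the
residues do not depend on $s$ and have their roots in $\Z_p$. We put $N'=N-g$ if
$\det(\cE_s,\na_s)$ is of Robba type for all $s\in S^\an$, and $N'=N$ otherwise.

\subsection{An exact formula for the radius}\label{sec:formula}

The generic fiber $U$ of a chart is contained in an affine open subset of $X$. So $\cE$
defines a finite projective module over $\cO(U)\otimes_kk[S]$. Choose finitely many
elements $v_\alpha$ of this module and linear forms $\varphi_\alpha$ on it with
$v=\sum_\alpha\varphi_\alpha(v)v_\alpha$ for all $v$. For a power $Q$ of $p$, define a
linear endomorphism $T_Q$ and functions $a_i\in\cO(U)\otimes_kk[S]$ by
$$T_Q(v)=\sum_\alpha\varphi_\alpha(v)\,x^Q\na_{d/dx}^Q(v_\alpha),\qquad
\det(Z-T_Q)=Z^n+\sum_{i=1}^na_iZ^{n-i}.$$

For each $i$, choose $N_i$ smooth unmarked closed points of $\wt X$ such that no nonzero
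section of $\cK^i(-\wt D)$ vanishes at all of them. This is possible because $\wt X$ is
reduced, and the property persists under ground extension. Lift these points to points
$z_{ij}\in X(k)$, and choose a chart containing each. Set
$$b_{ij}=a_i(z_{ij})\in k[S],\qquad 1\le i\le n,\quad 1\le j\le N_i .$$
If $N'=N-g$, discard the functions with $i=1$. By Lemma \ref{lem:dim}, there remain $N'$
functions. They depend on $Q$.

\begin{thm}\label{thm:formula}
Let $W\subset S^\an$ be compact and let $\rho_0>\omega$. For every sufficiently large power
$Q$ of $p$, and for all $s\in W$,
$$\max\bigl(\rho_0,\rho(s)\bigr)
=\max\Bigl(\rho_0,\ \max_{i,j}|b_{ij}(s)|^{1/(iQ)}\Bigr).$$
\end{thm}

\begin{proof}
Choose $B\ge1$ that bounds all the functions $\varphi_\beta(v_\alpha)$ and
$\varphi_\beta(\na_\theta v_\alpha)$ on $U\times W$, in all charts. Let $\kappa$ and $C$ be
as in \S\ref{sec:local}. We show that any $Q$ with
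$$\kappa BC|Q|<1\quad\text{and}\quad\rho_0^Q>|Q!|$$
will do. Represent $s\in W$ by a point of $S(K)$ with $K$ large, and specialize everything at
this point. Put $\sigma=\max(\rho_0,\rho(s))$ and choose $t\in K$ with $|t|=\sigma$. We apply
Proposition \ref{prop:beta} at all the vertices, with this same $t$. We obtain rational sections
$\beta_i$ of $\cK^i$ on $\wt X_{\wt K}$.

\emph{Step 1: comparison with $a_i$.} Let $\eta$ be a vertex in a chart. Rescale $x$ so that
$|x(\eta)|=1$, which changes neither $T_Q$ nor $dx/x$. The lattice $L_0$ spanned by the
$v_\alpha$ satisfies $\|\na\|_{L_0}\le B$. Let $L$ be given by Proposition \ref{prop:lattice}.
Then $|v_\alpha|_L\le1$ and $|\varphi_\alpha(v)|\le BC|v|_L$. Since
$$\na^Qv-x^{-Q}T_Q(v)=\sum_\alpha[\na^Q,\varphi_\alpha(v)]\,v_\alpha,$$
the estimate \eqref{eq:comm} gives $\|(tx)^{-Q}T_Q-t^{-Q}\na^Q\|_L\le\kappa BC|Q|<1$. By
Proposition \ref{prop:beta}, the function $t^{-iQ}a_i$ has absolute value $\le1$ at $\eta$, and
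its reduction there is $f_i^Q$, where $f_i=\beta_i/(dx/x)^i$. This holds at all vertices of the
chart. Hence
\begin{equation}\label{eq:red}
t^{-iQ}a_i\in\cO(\cU_{K^\circ}),\quad\text{with reduction }f_i^Q .
\end{equation}

\emph{Step 2: regularity.} By \eqref{eq:red}, $f_i^Q$ is regular on the special fiber of the
chart. So $f_i$ is regular on each component. Its two values at a node have the same $Q$-th power,
and are therefore equal. Thus $f_i$ is regular.

\emph{Step 3: vanishing along $\wt D$.} Let $z\in D\cap U$. By \eqref{eq:theta}, the endomorphism
$T_Q$ acts on the fiber at $z$ as $\prod_{m<Q}({\rm Res}_z\na-m)$. Its eigenvalues are of the form
$Q!\binom\alpha Q$ with $\alpha\in\Z_p$. They have absolute value at most $|Q!|<\sigma^Q$. By
\eqref{eq:red}, $f_i$ vanishes at the reduction of $z$. Together with Step 2, this gives
$$\beta_i\in H^0\bigl(\wt X_{\wt K},\cK^i(-\wt D)\bigr).$$

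\emph{Step 4: conclusion.} By \eqref{eq:red}, we have $|b_{ij}(s)|\le\sigma^{iQ}$ for all $i,j$.
This proves the formula if $\rho(s)<\rho_0$. Otherwise $\sigma=\rho(s)$ is the spectral radius at
some vertex, so some $\beta_i$ is nonzero. If the determinant is of Robba type, then $i\ge2$, by
part 3 of Proposition \ref{prop:beta}. The section $\beta_i$ does not vanish at the reduction of
some $z_{ij}$, and then $|b_{ij}(s)|=\sigma^{iQ}$.
\end{proof}

Letting $\rho_0$ tend to $\omega$, we recover in our setting a continuity statement of the kind
found in \cite{AY}.

\begin{cor}
The function $s\mapsto R(s)$ is continuous on $S^\an$.
\end{cor}

\subsection{The maximum principle}

\begin{thm}\label{thm:max}
Assume $\dim S\ge N'$. Let $P\in k[S]$ be nonzero and let $A>0$ be rational. Suppose that the set
$\{|P|R^A\ge\varepsilon\}$ is compact for every $\varepsilon>0$. Then $|P|R^A$ attains its maximum
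at a point of $\Lambda$. In particular $\Lambda\ne\emptyset$, and
\begin{equation}\label{eq:BW}
|P(s)|\le\|P\|_\Lambda\,R(s)^{-A}\qquad\text{for all }s\in S^\an .
\end{equation}
\end{thm}

\begin{proof}
If $N'=0$, then $\Lambda=S^\an$ by Theorem \ref{thm:formula}. Assume $N'\ge1$. The set $\Gamma$
where $|P|R^A$ is maximal is nonempty and compact. Suppose that it does not meet $\Lambda$. Then
$\rho>\rho_0$ on $\Gamma$ for some $\rho_0>\omega$. Apply Theorem \ref{thm:formula} to a compact
neighborhood of $\Gamma$, and raise the $b_{ij}$ to suitable powers. We obtain an open set
$O\supset\Gamma$, an integer $e\ge1$ and functions $B_1,\dots,B_{N'}\in k[S]$ with
$$\rho^e=\max_j|B_j|\quad\text{on }O.$$

The projection from a ground extension is surjective and compact. So we may assume that $\Gamma$
contains a rational point $s_0$, and that $\rho(s_0)^e=|B_1(s_0)|$. The $N'-1$ equations
$$B_1(s_0)B_j=B_j(s_0)B_1,\qquad j=2,\dots,N',$$
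define a closed subset of $S$ of dimension $\ge1$ at $s_0$. Let $Y$ be the normalization of an
irreducible closed curve through $s_0$ in this subset. Let $\Gamma'\subset O'$ be the inverse images
of $\Gamma$ and $O$ in $Y^\an$. The set $\Gamma'$ is nonempty and compact.

On $O'$ we have $\rho^e=|B_1|$. Hence a positive power of $|P|R^A$ is a constant multiple of
$|\phi|$ on $O'$, where $\phi=P^a/B_1^b$ for suitable positive integers $a,b$. So there is $\mu>0$
such that $|\phi|\le\mu$ on $O'$, with equality exactly on $\Gamma'$.

We claim that $\Gamma'$ is open. If $\phi$ is constant on $Y$, then $\Gamma'=O'$. Otherwise $\phi$
extends to a finite flat map from the smooth completion of $Y$ to $\PP^1$, whose analytification is
open. So $\phi(O')$ is an open subset of $\A^{1,\an}$ contained in the closed disk of radius $\mu$,
and it cannot contain the maximal point of that disk. The circle of radius $\mu$, with this point
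removed, is a union of open disks. Its inverse image in $O'$ is $\Gamma'$, which proves the claim.

But $Y$ is an irreducible affine curve, so $Y^\an$ is Hausdorff, connected and not compact. It has no
nonempty compact open subset. This is a contradiction.
\end{proof}

Call the family \emph{coercive} if for every $P\in k[S]$ the function $|P|R^A$ is bounded for some
$A>0$. It suffices to check this on generators of $k[S]$. By continuity, it also suffices to check it
on the dense subset $S(k)$ of $S^\an$.

\begin{cor}\label{cor:dense}
If the family is coercive and $\dim S\ge N'$, then $\Lambda$ is nonempty and compact, and it is
contained in no countable union of proper Zariski closed subsets of $S$.
\end{cor}

\begin{proof}
The sets $\{R\ge\varepsilon\}$ are closed and bounded, hence compact. In particular $\Lambda$ is compact.
If $|P|R^{A-1}$ is bounded, then $R$ is bounded below on $\{|P|R^A\ge\varepsilon\}$. So Theorem
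\ref{thm:max} applies to every $P\ne0$, for large $A$. It follows that $\Lambda\neq\emptyset$ and
$\|P\|_\Lambda>0$.

Suppose that $\Lambda$ is covered by the zero sets of nonzero functions $P_1,P_2,\dots$, and let $A_j$ be
an exponent for which $P_j$ satisfies \eqref{eq:BW}. Put $u_j=\log(|P_j|/\|P_j\|_\Lambda)$, and let
$s_*\in S^\an$ lie over the generic point of $S$. Choose positive rational numbers $\varepsilon_j$ such that
$\sum\varepsilon_jA_j$ and $\sum\varepsilon_j|u_j(s_*)|$ converge. On $\Lambda$, the functions
$U_m=\sum_{j\le m}\varepsilon_ju_j$ decrease to $-\infty$, and by compactness they do so uniformly. Applying
\eqref{eq:BW} to a product of powers of the $P_j$ gives
$$U_m(s_*)\le\sup_\Lambda U_m-\Bigl(\sum_j\varepsilon_jA_j\Bigr)\log R(s_*).$$
The left side is bounded, while the right side tends to $-\infty$.
\end{proof}

\begin{rmk}\label{rmk:field}
In the setting of the corollary, the density of $S(k)$ gives a bounded sequence $s_m\in S(k)$ with
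$R(s_m)\to1$. Fix a nonprincipal ultrafilter on the positive integers. Let $k^*$ be the complete valued field
of bounded sequences in $k$, modulo those that tend to $0$ along the ultrafilter. The sequence $(s_m)$ is a
point of $S(k^*)$, and its image in $S^\an$ is the limit of the $s_m$ along the ultrafilter. By continuity it is
of Robba type. So the one field $k^*$ serves in all our existence statements.
\end{rmk}

\subsection{Closed families}

Theorem \ref{thm:C} follows from Corollary \ref{cor:dense} and the next proposition.

\begin{prop}
A closed family is coercive.
\end{prop}

\begin{proof}
Fix a vertex $\eta$ and a coordinate $x\in k(X)$ at $\eta$. Let $V\subset X\setminus D$ be a nonempty affine open
subset on which $x$ is regular and \'etale. Choose $v_\alpha$ and $\varphi_\alpha$ as in \S\ref{sec:formula}, now
over $V\times S$. For $m\le n$, consider the $n\times n$ minors of the matrix
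$$\bigl(\varphi_\beta(\na^lv_\alpha)\bigr),$$
with rows indexed by $\beta$ and columns by the pairs $(\alpha,l)$, $0\le l\le m$. They lie in
$\cO(V)\otimes_kk[S]$. Expand them in a fixed $k$-basis of $\cO(V)$, and let $I_m\subset k[S]$ be the finite set of
their nonzero coefficients. Then $I_0\subset I_{n-1}\subset I_n$, and the elements of $I_0$ have no common zero. So
$I_n$ defines a morphism $\Phi$ from $S$ to a projective space. It takes values in the open set $\Pi$ where some
coordinate indexed by $I_{n-1}$ is nonzero.

We claim that $\Phi:S\to\Pi$ is finite. It is affine, so it suffices to check the valuative criterion of properness,
and we may use the ring $k[[h]]$. Let $s\in S(k((h)))$ with $\Phi(s)\in\Pi(k[[h]])$. This means that $I_{n-1}(s)$ and
$I_n(s)$ have the same least $h$-adic valuation. Let $\xi$ be the generic point of the closed fiber of
$X\times\Spec k[[h]]$. Let $L_m$ be the $\cO_\xi$-lattice spanned by the $\na_s^lv_\alpha$ with $l\le m$. The least
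valuation in $I_m(s)$ is the least valuation at $\xi$ of the minors, and this determines $\det L_m$. Hence
$L_{n-1}=L_n$, so this lattice is stable under $\na_s$. As the family is closed, $s\in S(k[[h]])$. This proves the
claim.

Now let $s\in S(k)$, and put $J_m(s)=\max_{y\in I_m}|y(s)|$. All norms on a finite-dimensional $k$-vector space are
equivalent. So $J_m(s)$ is comparable, uniformly in $s$, to the largest absolute value at $\eta$ of the corresponding
minors. Over $\sH(\eta)$, each nonzero $v_\alpha$ generates a differential submodule of some rank $d\le n$, with spectral
radius $\le\rho(s)$. By \eqref{eq:CD}, it is killed by a monic operator of order $d$ whose coefficients are bounded by
$\max(1,\rho(s))^n$. Multiplying on the left by $\partial^{n-d}$, we express $\na^nv_\alpha$ through
$v_\alpha,\dots,\na^{n-1}v_\alpha$ with the same bound on the coefficients. Therefore
$$J_n(s)\le{\rm const}\cdot\max(1,\rho(s))^{n^2}J_{n-1}(s).$$

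Let $P\in k[S]$. For each $y\in I_{n-1}$, the finiteness of $\Phi$ gives an equation of integral dependence of $P$ over
$k[y'/y:y'\in I_n]$. Use the one for which $|y(s)|=J_{n-1}(s)$. We find
$|P(s)|\le{\rm const}\cdot(J_n(s)/J_{n-1}(s))^a$, with $a$ independent of $s$. So $|P|R^{an^2}$ is bounded.
\end{proof}

\begin{rmk}\label{rmk:ext}
Let $D=\emptyset$, and suppose that the connection of $s\in S(k((h)))$ preserves a lattice $L$ at $\xi$. The sections of
$\cE_s$ whose germ at $\xi$ lies in $L$ form a reflexive sheaf on the regular surface $X\times\Spec k[[h]]$. This sheaf is
thus a vector bundle, and it is preserved by the connection. Consequently a family is closed whenever its classifying map to
the de Rham moduli space is proper. The number $N$ is half the dimension of that space.
\end{rmk}

\section{The case of Fuchsian operators}

\subsection{The space of accessory parameters}

Let $\cE$ be the bundle of logarithmic $(n-1)$-jets of $\cA$. Its graded pieces are $\cA\otimes\cK^j$, for $0\le j<n$. A Fuchsian
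operator defines a logarithmic connection on $\cE$, whose horizontal sections are the jets of the solutions. The eigenvalues of its
residue at $z$ are the $-\alpha_{z,j}$.

The local operators with the given exponents form a torsor under the sheaf $\cV$ of logarithmic operators
$\cA\to\cA\otimes\cK^n(-D)$ of order $<n$. The filtration of $\cV$ by the order has graded pieces $\cK^i(-D)$, in order $n-i$, for
$1\le i\le n$. Adding a section of $\cV$ with image $\gamma$ in $\cK(-D)=\Omega_X^1$ adds $\gamma$ to the determinant connection.

Relation \eqref{eq:fuchs} says that the prescribed residues of $\det\cE$ add up to $-\deg\cE$. So the connections $\delta$ on $\det\cE$
with these residues form a nonempty affine space of dimension $g$. By Lemma \ref{lem:dim}, the operators with a given determinant $\delta$
form a nonempty affine space of dimension $N-g$. Thus, in both cases of Theorem \ref{thm:A}, $S$ is an affine space of dimension $\ge N'$.

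The same lemma shows that the graded pieces of $H^0(X,\cV)$ are the spaces $H^0(X,\cK^i(-D))$. Choose an origin in $S$ and a basis of its
space of translations adapted to the filtration. This gives coordinates $s_j$, with weight $d_j=i$ for those that belong to
$H^0(X,\cK^i(-D))$.

\subsection{Existence and the Green function}

\begin{proof}[Proof of Theorem \ref{thm:A}]
At a vertex $\eta$, choose a coordinate and a generator of $\cA$. The operator of $s$ becomes
$\partial^n+c_1\partial^{n-1}+\dots+c_n$, where
$$c_i=\sum_{d_j=i}\gamma_js_j+(\text{an affine function of the $s_j$ with }d_j<i).$$
The elements $\gamma_j\in\sH(\eta)$ with $d_j=i$ are linearly independent over $k$. By \eqref{eq:CD},
$|c_i|\le\max(1,\rho(s))^i$. Induction on $i$ gives
\begin{equation}\label{eq:growth}
|s_j|\le{\rm const}\cdot R(s)^{-d_j}
\end{equation}
on $S(k)$, and hence on $S^\an$. So the family is coercive, and Corollary \ref{cor:dense} proves the assertions about $\Lambda$.

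Let $P$ be a nonconstant polynomial. By \eqref{eq:growth}, the function $|P|R^{\deg P}$ is bounded. So Theorem \ref{thm:max} applies for
every rational $A>\deg P$. Letting $A$ tend to $\deg P$ in \eqref{eq:BW} gives the inequality $\ge$ in \eqref{eq:green}.

For the converse, choose the $v_\alpha$ and $\varphi_\alpha$ of \S\ref{sec:formula} independent of $s$. In the frame of $\cE$ given by the
derivatives of orders $0,\dots,n-1$, the connection matrix is a companion matrix. Its $(l,l')$ entry has weighted degree at most $l-l'+1$. By
induction on $m$, the $l$-th component of $\na^mv_\alpha$ has weighted degree at most $m+l$. Hence
$$\deg b_{ij}\le i\,(Q+n-1).$$
Let $s\notin\Lambda$ and $\omega<\rho_0<\rho(s)$. Apply Theorem \ref{thm:formula} to $W=\Lambda\cup\{s\}$. For each large $Q$ there is a function
$b=b_{ij}$ with $|b(s)|=\rho(s)^{iQ}$ and $\|b\|_\Lambda\le\rho_0^{iQ}$. Then $b$ is nonconstant, and
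$$\frac1{\deg b}\log\frac{|b(s)|}{\|b\|_\Lambda}\ge\frac Q{Q+n-1}\log\frac{\rho(s)}{\rho_0}.$$
Letting $Q\to\infty$ and then $\rho_0\to\omega$ gives the inequality $\le$ in \eqref{eq:green}. If $s\in\Lambda$, the value $0$ is attained by
$P=s_1+c$, for a constant $c$ of large absolute value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unif}]
Take $D=\emptyset$, $n=2$, and $\cA$ with $\cA^{-2}\simeq\Omega^1_X$. Then $\det\cE\simeq\cO_X$. The operators whose determinant is the trivial
connection are the projective connections on $X$. By Theorem \ref{thm:A}, one of them is of Robba type after a ground extension. On each open disk it
has two solutions with invertible wronskian. Their ratio is an \'etale map to $\PP^1$, which is the developing map.
\end{proof}

\begin{rmk}
Suppose that $\dim S=1$, as for equations of order two with four singular points on $\PP^1$. By \eqref{eq:green}, if $\Lambda$ contains the maximal point of a
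closed disk, then it contains the whole disk. So in this case $\Lambda$ has a $k$-rational point as soon as $k$ is maximally complete.
\end{rmk}

\section{The case of semistable bundles}

In this section $D=\emptyset$, so $g\ge2$. We prove Theorem \ref{thm:B}.

\subsection{Stable bundles}

Let $\cE$ be stable of degree $0$. By the theorem of Weil and Atiyah \cite{At}, an indecomposable bundle of degree $0$ has a connection. So the connections on
$\cE$ form an affine space $S$ under $H^0(X,\End\cE\otimes\Omega_X^1)$. By Riemann--Roch, $\dim S=n^2(g-1)+1=N$.

This family is closed. Indeed, suppose that the connection $\na_s$ of $s\in S(k((h)))$ preserves a lattice at $\xi$. By Remark \ref{rmk:ext}, it preserves a vector
bundle $\cF$ on $X\times\Spec k[[h]]$ with generic fiber $\cE\otimes k((h))$. By Proposition A of the appendix, $\cF=h^m\cE\otimes k[[h]]$ for some $m$. So $\na_s$
preserves $\cE\otimes k[[h]]$, which means that $s\in S(k[[h]])$. Theorem \ref{thm:C} now gives Theorem \ref{thm:B} for stable bundles.

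\subsection{Extensions}

Let $\cE$ be semistable of degree $0$. After a ground extension, choose one connection of Robba type on each isomorphism class of stable factors of $\cE$. Every direct
sum of such factors acquires a connection, and all $\cO_X$-linear maps between these sums are horizontal. We show, by induction on the rank, that $\cE$ has a connection
of Robba type which induces the chosen one on its socle $\cE_1$, the largest polystable subbundle of degree $0$.

Give $\cE_2=\cE/\cE_1$ a connection by induction, and let $\cH$ be the bundle of homomorphisms from $\cE_2$ to $\cE_1$, with its induced connection. Every $\cO_X$-linear
map $\cE_1\to\cE_2$ factors through the socle of $\cE_2$, so it is horizontal. Thus $\na:H^0(\cH^\vee)\to H^0(\cH^\vee\otimes\Omega^1_X)$ is zero. By Serre duality, so is
the second map in the exact sequence
$$H^1_{\rm dR}(X,\cH)\longrightarrow H^1(X,\cH)\longrightarrow H^1(X,\cH\otimes\Omega_X^1).$$
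The class of the extension $\cE$ therefore lifts to an extension of connections. Every analytic $1$-form on an open disk has a primitive, so an extension of trivial connections
on an open disk is trivial. Hence the connection on $\cE$ is of Robba type. This completes the proof of Theorem \ref{thm:B}.

\section*{Appendix. Models of a stable bundle over a formal disk}
\addcontentsline{toc}{section}{Appendix. Models of a stable bundle over a formal disk}

The statement below is essentially a case of Simpson's closedness conjecture. That conjecture was proved by Dimakis and Schulz \cite{DS} in rank two, and by Hu \cite{Hu} in
any rank by means of the determinant of cohomology. We include a direct proof of the form we need. It uses elementary modifications in the manner of Langton \cite{Lan}.

Let $\cE$ be a stable bundle of degree $0$ on $X$. A \emph{model} is a vector bundle $\cF$ on $X\times\Spec k[[h]]$ whose generic fiber is identified with $\cE\otimes k((h))$. Its
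closed fiber $\bar\cF$ has degree $0$. Put $\cF_0=\cE\otimes k[[h]]$.

\begin{propA}
A model that admits a connection relative to $k[[h]]$ is of the form $h^m\cF_0$.
\end{propA}

\begin{proof}
\emph{An invariant of models.} Cover $X$ by two affine open sets $V_1,V_2$, with intersection $V_{12}$. Let $\cF_i$ be the $h$-adic completion of the module of sections of $\cF$ over
$V_i$. It is projective over $\cO(V_i)[[h]]$, and isomorphic to $\bar\cF(V_i)[[h]]$. Choose on $\cF_i$ a relative connection $\na_i$, and an operator $\delta_i$ satisfying the Leibniz rule
for $d/dh$. The operator $h\,d/dh$ acts on $\cF_i[1/h]=\cE(V_i)((h))$. Put
$$A_i=h\frac d{dh}-h\,\delta_i\in\End(\cF_i)[1/h].$$
On $V_{12}$ we have $A_1\equiv A_2$ modulo $h\End\cF$. Let $w(\cF)\in H^1(X,\Omega_X^1)$ be the \v Cech class of the coefficient of $h^0$ in
$$\tr\bigl((\na_1-\na_2)A_1\bigr)\in\Omega^1(V_{12})((h)).$$
This coefficient does not change if we replace $A_1$ by $A_2$, or if we change the $\delta_i$. Changing $\na_i$ alters it by a form that is regular on $V_i$, as one sees by computing with $A_i$.
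So $w(\cF)$ is well defined. It vanishes if $\cF$ has a global relative connection. It also vanishes for $\cF_0$, where we can take $A_i=0$.

\emph{Elementary modifications.} Let $\cG$ be a quotient bundle of $\bar\cF$, and let $\cF'$ be the kernel of $\cF\to\cG$, which is again a model. Over $V_i$, split the map $\bar\cF\to\cG$ and lift
the splitting to $\cF_i=P_i\oplus G_i$. Then $\cF'_i=P_i\oplus hG_i$. Let $\pi_i$ be the projection onto $G_i$, and choose $\na_i$ and $\delta_i$ that preserve both summands. For $\cF'$ we can use
$\na_i$ and $\delta_i-h^{-1}\pi_i$. This replaces $A_i$ by $A_i+\pi_i$. So $w(\cF')-w(\cF)$ is the class of $\tr((\na_1-\na_2)\pi_1)$ modulo $h$.

Modulo $h$, both $\na_i$ preserve the kernel of $\bar\cF\to\cG$. The last form is therefore the difference of the connections that they induce on $\det\cG$. Its class is the first Chern class of $\cG$,
up to a universal sign. For a suitable identification $H^1(X,\Omega^1_X)=k$, we obtain
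$$w(\cF')=w(\cF)+\deg\cG .$$

\emph{Conclusion.} Let $\cF$ admit a relative connection. Multiplying by a power of $h$, we may assume that $\cF_0\subset\cF$ and $\cF_0\not\subset h\cF$. Suppose that $\cF\ne\cF_0$. The map
$\cE\to\bar\cF$ is nonzero, and by Nakayama's lemma it is not an isomorphism. The two bundles have the same rank and degree, so it is not injective. As $\cE$ is stable, its image has positive degree. The
quotient $\cG$ of $\bar\cF$ by the saturation of this image has negative degree.

The corresponding modification satisfies $\cF_0\subset\cF'\subset\cF$ and $\cF_0\not\subset h\cF'$. The length of $\cF'/\cF_0$ at the generic point of the closed fiber is smaller than that of $\cF/\cF_0$. So
we reach $\cF_0$ after finitely many such steps, each along a quotient of negative degree. Then $0=w(\cF_0)-w(\cF)$ is a negative integer, which is impossible in characteristic $0$.
\end{proof}

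\end{document}
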